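# Deterministic weighted counting in sparse systems with a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a system of non-negative weighted constraints on $n$ variables, with boundedly many variables per constraint and constraints per variable, in which violated constraints can be repaired locally. We prove that if the Glauber dynamics has a constant spectral gap under every pinning, then the partition function can be approximated within relative error $\epsilon$ by a deterministic algorithm in time $\exp\{O(\ln^7(n/\epsilon))\}$. No zero-free region, spatial mixing or coupling condition is assumed. For such systems, this derandomizes the spectral independence method at quasi-polynomial cost. Applications include the hard-core model and hypergraph matchings beyond the uniqueness threshold, edge colorings, and weights of linear codes. The method also covers Ising models, sparse or dense, whose interaction spectrum lies in an interval of fixed length less than 1.

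## 1. Weighted counting under a spectral gap

**(1.1) Weight of a sparse system.** Let $V$ be a set of $n\ge 2$ variables taking values in $[q]=\{1,\dots,q\}$, whose elements we call *colors*. Fix $0<b\le 1$. A *sparse system* is a list of functions
$$f_1,\dots,f_m:\ [q]^V\longrightarrow\{0\}\cup[b,1],$$
called *constraints* and given by rational tables. Each constraint involves between $1$ and $r$ variables, and each variable is involved in at most $c$ constraints. Put
$$w(x)=\prod_{i=1}^m f_i(x),\qquad Z=\sum_{x\in[q]^V}w(x).$$

The system is *permissive* if for every $x\in[q]^V$ and $v\in V$ one can reset $x_v$ so that all constraints involving $v$ are positive. Examples are systems with positive constraints, independent sets, and proper colorings with more colors than the maximum degree. A permissive system has $Z>0$, so $\mu=w/Z$ is a probability measure.

**(1.2) Spectral gap.** A *pinning* of $\mu$ is a measure $\nu$ obtained by conditioning on the values of a set of variables. The set may be empty, and the values must have positive probability. The system *has gap* $\gamma>0$ if
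$$\gamma\operatorname{Var}_\nu f\ \le\ \sum_{v\in V}\mathbf E_\nu\operatorname{Var}_\nu\bigl(f\mid x_u:\ u\ne v\bigr)\tag{1.2.1}$$
for every pinning $\nu$ and every function $f$. This is the spectral gap of the Glauber dynamics that resamples each variable at rate 1.

To approximate $Z$ within relative error $\epsilon\in(0,1)$ means to compute $\ln Z$ within additive error $\epsilon$. Running times omit a factor polynomial in the length of the input.

**(1.3) Theorem.** *Fix $q,r,c,b$ and $\gamma>0$. There is a deterministic algorithm which, given a permissive sparse system with gap $\gamma$ and a number $\epsilon\in(0,1)$, approximates $Z$ within relative error $\epsilon$ in time*
$$\exp\bigl\{O\bigl(\ln^7(n/\epsilon)\bigr)\bigr\}.$$

**(1.4) Comparison with earlier methods.** Condition (1.2.1) gives a randomized polynomial time algorithm. Deterministic algorithms have relied on other hypotheses:

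- decay of correlations [We06];
- absence of complex zeros [Ba16], [PR17], which is how Barvinok and Regts [BR19] treat sparse linear systems;
- couplings with few disagreements [Mo19], [F+23], [C+24].

The closest general result is that of Chen, Feng, Guo, Zhang and Zou [C+24], who obtain a deterministic polynomial time algorithm from *coupling independence*. Yin and Zhang [YZ26] treat high temperatures with unbounded degrees. For certain random instances, zero-free regions beyond the worst-case thresholds are established in [B+25] and [CWZ26].

In their usual worst-case forms, the three hypotheses above bound the sum of the influences of one variable on the others. Condition (1.2.1) controls only the eigenvalues of the influence matrix. For example, the zero-field Ising model on a $d$-ary tree with coupling $\beta>0$ has a gap when $4\beta\sqrt d<1$, see Section 2.4. The sum of the covariances with the root is $\sum_k(d\tanh\beta)^k$, which is unbounded when $d\tanh\beta>1$.

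To our knowledge, no deterministic quasi-polynomial algorithm was known under (1.2.1) alone. We do not obtain polynomial time, and the constant in the exponent is very large.

For quadratic interactions, sparsity can be dropped.

**(1.5) Theorem.** *Fix $\gamma\in(0,1)$. Let $Q$ be a rational symmetric $n\times n$ matrix with $\lambda_{\max}(Q)-\lambda_{\min}(Q)\le1-\gamma$, and let $h\in\mathbb Q^n$. Then*
$$Z=\sum_{x\in\{-1,1\}^n}\exp\Bigl\{\tfrac12\langle x,Qx\rangle+\langle h,x\rangle\Bigr\}$$
*can be approximated deterministically within relative error $\epsilon$ in time $\exp\{O(\ln^7(n/\epsilon))\}$.*

**Organization.** Section 2 contains applications. Section 3 shows that the gap survives bounded changes of the measure at well-separated places. In Section 4 we encode $\mu$ by a smooth Gaussian integral that splits into boundedly many log-concave integrations. In Section 5 we perform these by nested Langevin iterations and show that polylogarithmically many random bits suffice. The algorithm enumerates all values of these bits.

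## 2. Combinatorial applications

In each sparse application, the degrees and the weights are fixed in advance. Constraints are rescaled to have maximum at most 1.

**(2.1) Spectral independence and colorings.** Spectral independence [ALO20] means that the largest eigenvalue of the influence matrix is bounded under all pinnings. Chen, Liu and Vigoda [CLV21] proved that it implies (1.2.1) for pairwise interactions of bounded degree, provided that, under all pinnings, the non-zero marginals are bounded below and the dynamics is irreducible. Theorem 1.3 therefore applies to every permissive system in this class.

For instance, Wang, Zhang and Zhang [WZZ24] established spectral independence for proper edge colorings of graphs of maximum degree $d$ with $(2+o(1))d$ colors. These colorings can thus be counted approximately in deterministic quasi-polynomial time.

**(2.2) The hard-core model.** Let $Z=\sum_S\lambda^{|S|}$, where $S$ ranges over the independent sets of a graph of bounded degree. Let $-\theta$ be the least eigenvalue of its adjacency matrix. Chen, Chen, Chen, Yin and Zhang [C+25] proved rapid mixing when
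$$\lambda(\theta-1)\le1-\kappa\quad\text{for a fixed }\kappa\in(0,1).\tag{2.2.1}$$
In this range the system has gap $\kappa/(1+\lambda)$, as we recall after Lemma 3.2. Theorem 1.3 therefore applies to *every* $d$-regular graph with $\theta\le2\sqrt{d-1}$, for $\lambda$ up to order $d^{-1/2}$. The uniqueness threshold of [We06] has order $1/d$.

Guo and Zhang [GZ26] proved (1.2.1) with $\gamma=1/2$ for all planar graphs and $\lambda\le1/1443$. Hence Theorem 1.3 covers that range on planar graphs of any fixed maximum degree.

**(2.3) Matchings in hypergraphs.** Suppose that a hypergraph has degrees at most $d$, edges of size at most $k\ge3$, and that two distinct edges share at most one vertex. Its matchings are the independent sets of the intersection graph of the edges. The adjacency matrix of that graph is a Gram matrix minus a diagonal matrix with entries at most $k$, so $\theta\le k$. Thus the sum of $\lambda^{|M|}$ over all matchings $M$ can be approximated for
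$$0<\lambda<\frac1{k-1},$$
for every fixed $d$. Decay of correlations reaches $\lambda$ of order $1/(dk)$ [SYZ19].

**(2.4) Codes and the Ising model.** Let $X\subset\mathbb F_p^{\,m}$ be the kernel of a sparse $n\times m$ matrix with columns $a_1,\dots,a_m$. Its weight in the sense of [BR19] satisfies
$$w(X)=\sum_{x\in X}\ \prod_{j:\,x_j\ne0}w_j=p^{-n}\sum_{y\in\mathbb F_p^{\,n}}\prod_{j=1}^m\bigl(1-w_j+p\,w_j\mathbf 1_{\langle y,a_j\rangle=0}\bigr).$$
If the $w_j$ lie in a fixed compact subinterval of $(-1/(p-1),1)$, the right side comes from a permissive sparse system.

For $p=2$ and two non-zero entries per column, this is an Ising model with couplings $\operatorname{artanh}w_j$. Eldan, Koehler and Zeitouni [EKZ22] proved (1.2.1) under the hypothesis of Theorem 1.5. Suppose that there are at most $d$ variables per equation and that the signs of the $w_j$ form a signed adjacency matrix of norm $O(\sqrt d)$. Then weights of a common modulus up to order $d^{-1/2}$ are allowed. The zero-free region of [BR19] has radius of order $1/d$.

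## 3. Tilting the measure

Join two variables if they occur in a common constraint. The resulting graph on $V$ has degrees at most $\Delta=rc$. Let $B_v$ be the ball of radius 2 about $v$. A set of vertices is *$R$-separated* if its pairwise distances exceed $R$. Implied constants never depend on $n$ or on the accuracy.

**(3.1) Lemma.** *For every $\delta>0$ there is $R\ge5$, depending only on $\delta,\Delta,\gamma$, with the following property. If $\nu$ is a pinning, $\mathcal A$ is $R$-separated, and $g_v$ depends only on the variables in $B_v$, then*
$$\operatorname{Var}_\nu\sum_{v\in\mathcal A}g_v\le(1+\delta)\sum_{v\in\mathcal A}\operatorname{Var}_\nu g_v.$$

*Proof.* Let $P_u$ be the orthogonal projection in $L^2(\nu)$ that averages over $x_u$. Projections at non-adjacent vertices commute. Order the vertices $u_1,\dots,u_n$ according to a proper $(\Delta+1)$-coloring, and put $\mathcal P=P_{u_n}\cdots P_{u_1}$.

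We first recall the detectability estimate of [AAV16]. For $\varphi_0$ of mean zero, let $\varphi_i=P_{u_i}\varphi_{i-1}$. The number $\|\varphi_i-P_u\varphi_i\|$ vanishes when $u_i=u$. Afterwards it increases only at steps with $u_i$ adjacent to $u$, and then by at most $\|\varphi_i-\varphi_{i-1}\|$. Hence
$$\gamma\|\varphi_n\|^2\le\sum_u\|\varphi_n-P_u\varphi_n\|^2\le\Delta^2\sum_i\|\varphi_i-\varphi_{i-1}\|^2=\Delta^2\bigl(\|\varphi_0\|^2-\|\varphi_n\|^2\bigr).$$
So $\mathcal P$ multiplies variances by at most $a=(1+\gamma/\Delta^2)^{-1}$.

Choose $k$ with $(1-a^k)^{-1}\le1+\delta$. Choose $R$ so that the balls of radius $2+k(\Delta+1)$ about the points of $\mathcal A$ are disjoint and non-adjacent. Let $P$ be the conditional expectation given the variables outside these balls, and let $g=\sum g_v$.

In forming $\mathcal P^kg_v$, only projections inside the ball about $v$ act non-trivially. Thus $Pg=P\mathcal P^kg$. The balls are conditionally independent, so
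$$\operatorname{Var}g\le\operatorname{Var}Pg+\sum_v\operatorname{Var}g_v\le a^k\operatorname{Var}g+\sum_v\operatorname{Var}g_v.\qquad\square$$

The next lemma is a case of the Bochner method of Boudou, Caputo, Dai Pra and Posta [B+06].

**(3.2) Lemma.** *Let $\pi$ be a probability measure on the subsets of a finite set, with support closed under taking subsets. For distinct $e,e'\notin S$, put*
$$r_e(S)=\frac{\pi(S+e)}{\pi(S)},\qquad r_{ee'}(S)=\frac{\pi(S+e+e')}{\pi(S)},$$
*and let these numbers be zero otherwise. Suppose that $\kappa>0$ and*
$$\sum_{e,e'}r_{ee'}u_eu_{e'}-\Bigl(\sum_er_eu_e\Bigr)^2\le(1-\kappa)\sum_er_eu_e^2\tag{3.2.1}$$
*for every $S$ in the support and every real vector $u$. Then, with $D_eF(S)=F(S+e)-F(S)$,*
$$\kappa\operatorname{Var}_\pi F\le\mathbf E\sum_er_e(D_eF)^2.$$

*Proof.* Let $\mathcal L$ generate the chain that adds $e$ at rate $r_e$ and deletes each element at rate 1. This chain is irreducible and reversible, with Dirichlet form $\mathbf E\sum r_eu_e^2$, where $u_e=D_eF$. Expanding the square and shifting $S$ in the deletion terms gives
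$$\mathbf E(\mathcal LF)^2=\mathbf E\Bigl[\sum_er_eu_e^2+\Bigl(\sum_er_eu_e\Bigr)^2+\sum_{e,e'}r_{ee'}\bigl(u_e(S+e')-2u_e(S)\bigr)u_{e'}(S+e)\Bigr].$$
After symmetrization in $e,e'$, the last sum equals $\sum r_{ee'}\bigl((D_eD_{e'}F)^2-u_eu_{e'}\bigr)$. Hence $\mathbf E(\mathcal LF)^2\ge\kappa\,\mathbf E\sum r_eu_e^2$. Applying this to the eigenfunctions of $\mathcal L$ proves the lemma. $\square$

For the hard-core model, the left side of (3.2.1) is at most $\lambda^2(\theta-1)\sum u_e^2$, the sum being over the vertices that can be added to $S$. So (2.2.1) implies (3.2.1). The right side of (1.2.1) equals $(1+\lambda)^{-1}\mathbf E\sum r_e(D_ef)^2$, and pinnings are hard-core models on induced subgraphs. This gives the gap claimed in Section 2.2.

**(3.3) Lemma.** *For every $\beta\in(0,1)$ there is $R\ge 5$ with the following property. Let $\nu$ be a pinning and let $\mathcal A$ be $R$-separated. For $v\in\mathcal A$, let $t_v$ be a function of the variables in $B_v$ with values in $[\beta,1/\beta]$. Then the probability measure $\nu'\propto\nu\prod_vt_v$ satisfies*
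$$\operatorname{Var}_{\nu'}f\le\frac5{\beta^2\gamma}\sum_{u\in V}\mathbf E_{\nu'}(\nabla_uf)^2$$
*for all $f:[q]^V\to\mathbb R$. Here $\nabla_uf(x)$ is the largest absolute change in $f$ caused by resetting $x_u$.*

*Proof.* Take $R$ from Lemma 3.1 with $\delta=\beta^2/2$. Write $t_v/\beta=1+\sum_e\lambda_e\mathbf 1_e$, where $e$ runs over the events specifying all variables in $B_v$, and $0\le\lambda_e\le\beta^{-2}$. Expanding the product gives
$$\nu'=\sum_S\pi(S)\nu_S,\qquad\pi(S)\propto\nu\Bigl(\bigcap_{e\in S}e\Bigr)\prod_{e\in S}\lambda_e,$$
where $\nu_S$ is the pinning of $\nu$ by the events in $S$. For $e\notin S$ we have $r_e=\lambda_e\nu_S(e)$.

Given $S$ and $u$, let $g_v=\sum\lambda_eu_e\mathbf 1_e$, summed over the events $e\notin S$ belonging to $v$. Events belonging to the same $v$ are disjoint. Therefore
$$\sum_v\mathbf E_{\nu_S}g_v^2\le\beta^{-2}\sum_er_eu_e^2,$$
and the left side of (3.2.1) is at most $\sum_{v\ne v'}\operatorname{Cov}_{\nu_S}(g_v,g_{v'})$. By Lemma 3.1, condition (3.2.1) holds with $\kappa=1/2$.

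Now take $F(S)=\mathbf E_{\nu_S}f$ and $u_e=D_eF$. By Cauchy–Schwarz and Lemma 3.1,
$$\sum_er_eu_e^2=\operatorname{Cov}_{\nu_S}\Bigl(f,\sum_vg_v\Bigr)\le\bigl(\operatorname{Var}_{\nu_S}f\bigr)^{1/2}\Bigl(2\beta^{-2}\sum_er_eu_e^2\Bigr)^{1/2}.$$
Lemma 3.2 yields $\operatorname{Var}_\pi F\le4\beta^{-2}\mathbf E_\pi\operatorname{Var}_{\nu_S}f$. Hence $\operatorname{Var}_{\nu'}f\le5\beta^{-2}\mathbf E_\pi\operatorname{Var}_{\nu_S}f$. It remains to apply (1.2.1) to each $\nu_S$. $\square$

**(3.4) Regular maps.** For a smooth map $F:\mathbb R^a\to\mathbb R^{a'}$, let $\|D^kF\|$ be the operator norm of its $k$-th derivative, viewed as a map from the *Hilbert* tensor power $(\mathbb R^a)^{\otimes k}$ to $\mathbb R^{a'}$. For scalar functions this is the Hilbert–Schmidt norm. Call $F$ *$A$-regular* if
$$\|D^kF\|\le A^k(k!)^2\quad\text{for all }k\ge1.$$
We use this notion both at a point and uniformly over all points. "Regular" means $O(1)$-regular.

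For an integer $K\ge1$, put $[F](\lambda)=\sum_{k=1}^K\|D^kF\|\lambda^k/k!$. Operator norms multiply under tensor products, so the chain rule gives $[F\circ G](\lambda)\le[F]([G](\lambda))$. Since $k!\le K^{k-1}$ for $k\le K$, an $A$-regular map satisfies
$$[F](\lambda)\le2A\lambda\quad\text{for}\quad0\le\lambda\le\frac1{2AK}.\tag{3.4.1}$$
Conversely, if (3.4.1) holds for every $K$, then taking $K=k$ shows that $F$ is $2eA$-regular. Thus a composition of two regular maps is regular.

A map is also regular if each output is a regular function of $O(1)$ inputs and each input affects $O(1)$ outputs. This follows from Cauchy–Schwarz. We call such maps *local*.

**(3.5) Lemma.** *In the setting of Lemma 3.3, let $X(x)$ be the vector of indicators of the events $x_{B_v}=\alpha$, for $v\in\mathcal A$ and $\alpha\in[q]^{B_v}$. Let $\Phi(h)=\ln\mathbf E_\nu e^{\langle h,X\rangle}$. Then $\nabla\Phi$ is regular at every $h$ with $\|h\|_\infty\le\ln(1/\beta)$.*

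*Proof.* Take expectations with respect to $\nu'\propto\nu e^{\langle h,X\rangle}$. Define symmetric tensors $\Lambda_k(x)$ by
$$\frac{e^{\langle p,X(x)\rangle}}{\mathbf Ee^{\langle p,X\rangle}}=\sum_{k\ge0}\langle\Lambda_k(x),p^{\otimes k}\rangle.$$
Then $\Lambda_0=1$, $\Lambda_1=X-\mathbf EX$, and $\mathbf E\Lambda_k=0$ for $k\ge1$. Let $a_k$ be the maximum of $\|\langle\mathsf T,\Lambda_k\rangle\|_{L^2(\nu')}$ over symmetric tensors $\mathsf T$ of norm 1.

Resetting a variable in $B_v$ changes $X$ by one of $O(1)$ vectors $d$. Each has length at most $\sqrt2$ and is supported on the coordinates belonging to $v$. The generating function is multiplied by $e^{\langle p,d\rangle}$, so $\langle\mathsf T,\Lambda_k\rangle$ changes by
$$\sum_{i=1}^k\frac1{i!}\langle\mathsf T,d^{\otimes i}\otimes\Lambda_{k-i}\rangle.$$
For fixed $d$, the $L^2$ norm of this expression is at most $\|\mathsf T_v\|\sum_i2^{i/2}a_{k-i}/i!$. Here $\mathsf T_v$ is the part of $\mathsf T$ whose first index belongs to $v$.

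Since $\sum_v\|\mathsf T_v\|^2=1$, Lemma 3.3 gives $a_k\le O(1)\max_{i<k}a_i$. Hence $a_k\le O(1)^k$. Finally, $D^k\nabla\Phi(h)=k!\,\mathbf E(\Lambda_1\otimes\Lambda_k)$ has norm at most $k!\,a_1a_k$. $\square$

## 4. Passing to a Gaussian integral

We reveal the variables gradually by Gaussian noise, in the spirit of stochastic localization [El13]. Our hypothesis concerns only pinnings, so we arrange that the partly revealed variables are always well separated.

**(4.1) Labels.** Put
$$\beta=\min\bigl\{2^{-q},\ b^{c(\Delta+1)}q^{-\Delta-1}\bigr\},$$
and fix $R$ from Lemma 3.3. Partition $V$ greedily into $R$-separated classes $V_1,\dots,V_H$, where $H=O(1)$. A vertex is *earlier* than another if its class has a smaller index.

Let $\mathcal L_v(x)$ be the set of colors at $v$ that make positive all constraints involving $v$ and otherwise only earlier vertices. This list depends only on the earlier neighbors of $v$. It is non-empty by permissiveness.

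A *label* is a vector $\ell_v\in\{-1,1\}^q$. It selects the first color $a\in\mathcal L_v$ with $\ell_{v,a}=1$, or the last color of $\mathcal L_v$ if there is no such $a$. Decoding class by class turns any array $\ell$ of labels into an assignment $x(\ell)$ of positive weight.

Sample $x$ from $\mu$. Then choose the labels independently, with $\ell_v$ uniform among the $n_v(x)\ge1$ labels that select $x_v$ from $\mathcal L_v(x)$. Thus
$$\mathbf P(\ell)=\mu(x(\ell))\prod_vn_v(x(\ell))^{-1}>0.\tag{4.1.1}$$
Let $N=qn$. For $z\in[-1,1]^N$, define the positive multi-affine function
$$P(z)=\mathbf E\prod_{v,a}(1+z_{v,a}\ell_{v,a})=\mathbf E_\mu\prod_vt_v,\qquad t_v=\mathbf E\Bigl[\prod_a(1+z_{v,a}\ell_{v,a})\Bigm|x\Bigr].$$
We have $0\le t_v\le2^q$. If $z_v=0$, then $t_v=1$. If $z_v\in\{-1,1\}^q$, then $t_v$ forces $x_v$ to be the color selected by $z_v$.

For a fixed list, the average of $t_v$ over its colors, with weights $n_v/2^q$, is 1. Hence $t_v\ge1$ for some color in the list.

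**(4.2) The integrands.** Let $\chi(u)=0$ for $u\le0$, let $\chi(u)=1$ for $u\ge1$, and put
$$\chi(u)=\frac{e^{-1/u}}{e^{-1/u}+e^{-1/(1-u)}}\quad\text{for }0<u<1.$$
This standard cutoff belongs to the Gevrey class of order 2, that is, it is regular. For a small constant $\eta\le 1/10$, to be chosen below, put
$$\chi_k(u)=\chi\bigl(|u|/\eta-2k-1\bigr),\qquad\phi(u)=\chi_0(u)\operatorname{sign}u,\qquad\eta_*=(2H+4)\eta.$$
Let $\phi_\tau(u)=\mathbf E\phi(u+\sqrt\tau g)$, where $g$ is standard Gaussian. For $v\in V_k$ and $y\in\mathbb R^N$, define the *gate*
$$\omega_v(y)=\prod_{u,a}\chi_k(y_{u,a}).$$
The product is over all colors $a$ and all earlier vertices $u$ within distance $kR$ of $v$.

Let $I$ be a large constant perfect square, and put $\sigma=I^{-1/2}$ and $J=HI$. For $0\le j\le J$, let
$$k(j)=\max\{1,\lceil j/I\rceil\},\qquad\tau_j=k(j)-j/I.$$
Let $E_j\subset\mathbb R^N$ be the coordinate subspace of the first $k(j)$ classes, and let $\mathrm{pr}_j$ be the projection onto it. Let $\Pi_j$ be the projection onto the coordinates of $V_{k(j)}$.

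For $y\in E_j$, define $W_j(y)=P(z)$, where
$$z_{v,a}=\begin{cases}\omega_v(y)\,\phi(y_{v,a})&\text{if }v\text{ is in a class before }V_{k(j)},\\ \omega_v(y)\,\phi_{\tau_j}(y_{v,a})&\text{if }v\in V_{k(j)},\\ 0&\text{otherwise.}\end{cases}$$
Put $F_j=\nabla\ln W_j:E_j\to E_j$.

The function $P$ is multi-affine, the gates involve only earlier classes, and $\phi_1(0)=0$. Consequently,
$$W_{j-1}(y)=\mathbf E\,W_j(y+\sigma g)\quad\text{for }y\in E_{j-1},$$
where $g$ is standard Gaussian in the range of $\Pi_j$. Differentiation gives
$$F_{j-1}(y)=\mathrm{pr}_{j-1}\,\mathbf EF_j(y+\sigma\xi^*),\tag{4.2.1}$$
where $\xi^*$ has density proportional to $e^{-|\xi|^2/2}W_j(y+\sigma\xi)$. Also,
$$F_0(0)_{v,a}=\phi_1'(0)\,\mathbf E\ell_{v,a}\quad\text{for }v\in V_1,\qquad\phi_1'(0)=\mathbf E\,g\phi(g)\ge\tfrac12.\tag{4.2.2}$$

**(4.3) Lemma.** *There is a constant $A$, independent of $I$, such that each $F_j$ is $A$-regular and has coordinates bounded by $A$. There is also a constant $C$, independent of both $I$ and $\eta$, such that*
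$$\|\Pi_jF_j\|_\infty\le d_j:=C(\tau_j+\eta_*^2)^{-1/2}.$$

*Proof.* Fix $y\in E_j$. Let $\mathcal F$ be the set of vertices $v$ for which $z_v$ is constant near $y$, with value in $\{-1,1\}^q$. Let $\mathcal A$ consist of the remaining vertices for which $z_v$ is not identically zero near $y$.

Suppose that $v\in V_k$ lies in $\mathcal F\cup\mathcal A$. Then $y$ is in the support of $\omega_v$, so every coordinate in that gate has modulus at least $(2k+1)\eta$. Near $y$, all cutoffs $\chi_{k'}$ with $k'<k$ equal 1 on these coordinates. It follows that

$$\text{every earlier vertex within distance }R\text{ of }v\text{ belongs to }\mathcal F.\tag{4.3.1}$$

In particular, $\mathcal A$ is $R$-separated.

By (4.3.1), the vectors $z_v$ with $v\in\mathcal F$ decode to an assignment of $\mathcal F$. All constraints within $\mathcal F$ are positive on it. Permissiveness extends it to an assignment of positive weight. Let $\nu$ be the corresponding pinning. Near $y$,
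$$W_j=\mathrm{const}\cdot\mathbf E_\nu\prod_{v\in\mathcal A}t_v.$$

For $v\in\mathcal A$, let $U_v$ consist of $v$ and its later neighbors. None of these is pinned, by (4.3.1). Let $\bar t_v$ be the conditional expectation of $t_v$ given the variables outside $U_v$. It depends only on $z_v$ and the variables in $B_v$. The sets $U_v$ are disjoint and non-adjacent, so we may replace every $t_v$ by $\bar t_v$.

Starting from any assignment in the support of $\nu$, we can give $v$ any color in its list and then repair its later neighbors one at a time. The result has positive weight. So each color in the list has conditional probability at least $\beta$, and $\beta\le\bar t_v\le1/\beta$. On configurations of $B_v$ that have probability zero, set $\bar t_v=1$.

Near $y$ we now have $\ln W_j=\mathrm{const}+\Phi(h)$, where $h_{v,\alpha}=\ln\bar t_v(\alpha)$. Therefore
$$F_j=\sum_{v,\alpha}p_{v,\alpha}\nabla h_{v,\alpha},\qquad p=\nabla\Phi(h),\qquad0\le p_{v,\alpha}\le1.$$
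The maps $y\mapsto h$ and $(y,p)\mapsto\sum p_{v,\alpha}\nabla h_{v,\alpha}$ are local. Their bounds are uniform in $\tau_j$, since convolution does not increase derivative bounds. Lemma 3.5 proves the first assertion.

A coordinate $y_{v,a}$ with $v\in V_{k(j)}$ enters only $z_{v,a}$. Hence $|F_j(y)_{v,a}|\le2^q\beta^{-1}\|\phi'_{\tau_j}\|_\infty$. The second assertion follows from $\|\phi'_\tau\|_\infty\le\min\{\tau^{-1/2},O(1/\eta)\}$. $\square$

Next we locate points at which $F_J$ is easy to compute. Fix an accuracy $\delta\in(0,1/2)$ and put $L=\lceil\log_2(n/\delta)\rceil$. Two vertices are *linked* if their distance is at most $2H(R+1)$. A vertex $v$ is *low* at $y$ if $|y_{v,a}|\le\eta_*$ for some $a$. The components of the low vertices under linking are called *clusters*. The point $y$ is *good* if every cluster has fewer than $L$ vertices.

**(4.4) Lemma.** *If $y$ is good, then $F_J(y)$ can be computed within $\delta$ in time $e^{O(L)}$. Moreover, on the cube $\|y'-y\|_\infty\le\eta$, each coordinate of $F_J(y')$ depends on at most $qL$ coordinates of $y'$.*

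*Proof.* Let $\|y'-y\|_\infty<2\eta$. Then $z_v(y')$ depends only on the coordinates of vertices that are low at $y$ and within distance $HR$ of $v$. If there are none, $z_v$ is a fixed vector in $\{-1,1\}^q$, and it fixes the label of $v$ in the sum defining $P(z)$. Otherwise these low vertices lie in a single cluster, to which we attach $v$.

The color $x_v(\ell)$ depends only on labels within distance $H-1$ of $v$. By (4.1.1), $Z\,\mathbf P(\ell)$ is therefore a product of explicit positive factors, each depending on the labels in a set of diameter at most $2H$. No factor involves vertices attached to two different clusters.

Thus $W_J(y')$ is a constant times a product of functions, one for each cluster and depending only on its coordinates. Each function is an explicit sum of $e^{O(L)}$ terms and is at least $e^{-O(L)}$. Taking logarithmic derivatives proves both claims. $\square$

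Let $\mathcal C$ be the family of sets obtained by taking $L$ vertices, connected under linking, and choosing one coordinate at each. The standard bound on connected subgraphs gives $|\mathcal C|\le nA_0^L$, where $A_0$ is independent of $\eta$ and $I$. The following functions will show that drifts bounded by $d_j$ rarely lead to large clusters.

**(4.5) Lemma.** *For sufficiently small $\eta$, and then sufficiently large $I$, there are bounded non-negative functions $\theta_0,\dots,\theta_I$ and $\psi_0,\dots,\psi_{I-1}$ on $\mathbb R$ such that:*

1. *$\theta_0(u)\ge1$ for $|u|\le\eta_*$, and $\theta_I(0)\le1/(2A_0)$;*
2. *$\psi_i(u)\ge\theta_i(u+e)$ whenever $|e|\le C\sigma^2(i\sigma^2+\eta_*^2)^{-1/2}+\sigma^3$;*
3. *$\mathbf E\psi_i(u+\sigma g)\le\theta_{i+1}(u)$ for every centered Gaussian $g$ with variance in $[1-\sigma,1]$;*
4. *$\|\psi_i^{(k)}\|_\infty\le O(1)^{k+1}k!$ for all $k\ge0$.*

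*Proof.* Let $\Psi(u)=\int_{|u|}^\infty te^{2Ct-t^2/4}\,dt$. Direct differentiation gives
$$\tfrac12\Psi''+C|\Psi'|+\tfrac u2\Psi'=-\bigl(\tfrac12+\tfrac{u^2}4\bigr)e^{2C|u|-u^2/4}\le-\alpha\Psi$$
for some $\alpha>0$ depending only on $C$. Hence the function
$$\vartheta(s,u)=(\eta_*^2/s)^\alpha\,\Psi(u/\sqrt s)/\Psi(1)$$
satisfies $\vartheta_s\ge\frac12\vartheta_{uu}+Cs^{-1/2}|\vartheta_u|$. Choose $\eta$ so small that $\eta_*^{2\alpha}\Psi(0)/\Psi(1)\le1/(4A_0)$.

For $\eta_*^2\le s\le1+\eta_*^2$, the derivatives in this differential inequality are bounded and Lipschitz. Let $s=\eta_*^2+i\sigma^2$, and let $\psi^\circ(u)$ be the supremum of $\vartheta(s,u+e)$ over the range of $e$ in (2). Taylor's formula gives
$$\mathbf E\psi^\circ(u+\sigma g)\le\vartheta+\sigma^2\bigl(\tfrac12\vartheta_{uu}+Cs^{-1/2}|\vartheta_u|\bigr)+O(\sigma^3)\le\vartheta(s+\sigma^2,u)+O(\sigma^3).$$
The constants here are independent of $I$.

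The function $\psi^\circ$ is $O(1)$-Lipschitz. Convolving it with a Gaussian of standard deviation $\sigma^3$ and adding $O(\sigma^3)$ gives a majorant that satisfies (4) and exceeds $\psi^\circ$ by $O(\sigma^3)$.

For a large constant $A_1$ independent of $I$, let $\psi_i$ be this majorant plus $A_1i\sigma^3$, and let
$$\theta_i=\vartheta(\eta_*^2+i\sigma^2,\cdot)+A_1i\sigma^3.$$
Then (2)–(4) hold. Since $I\sigma^3=\sigma$, property (1) holds for large $I$. $\square$

Fix such $\eta$ and $I$, requiring also that $A\sigma^2\le1/4$. From now on $J$ is a constant.

For a coordinate $u$ belonging to $V_k$, let $i(j,u)=\min\{I,\max\{0,kI-j\}\}$. Put
$$\Theta_j(y)=\sum_{U\in\mathcal C}\ \prod_{u\in U}\theta_{i(j,u)}(y_u).$$
By property (1),
$$\Theta_0(0)\le\delta,\qquad\Theta_J(y)\ge1\ \text{ if }y\text{ is not good}.\tag{4.5.1}$$

## 5. The algorithm and the proofs of Theorems 1.3 and 1.5

**(5.1) Langevin runs.** Choose a step size $\zeta\in(0,1)$ and a number of steps $T$. A *noise* of level $j$ is an array $g=(g_0,\dots,g_T)$ of vectors in the range of $\Pi_j$. Put
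$$\Gamma_0=g_0,\qquad\Gamma_{t+1}=(1-\zeta)\Gamma_t+\sqrt{2\zeta-\zeta^2}\,g_{t+1}.$$
Each linear map $g\mapsto\Gamma_t$ has orthonormal rows.

A *run* of level $j$ from $y\in E_{j-1}$ is a sequence of pairs $(Y_t,M_t)$ in $E_j\times E_j$ with
$$Y_t=y+\sigma\Gamma_t+\sigma^2\sum_{s<t}\zeta(1-\zeta)^{t-1-s}\,\Pi_jM_s,\qquad 0\le t\le T.\tag{5.1.1}$$
The run is *exact* if $M_t=F_j(Y_t)$ for all $t$. The *defect* of a random run is $\max_t\mathbf E|M_t-F_j(Y_t)|$.

The map $F_j$ is $A$-Lipschitz, $A\sigma^2\le1/4$, and the weights $\zeta(1-\zeta)^{t-1-s}$ sum to at most 1. So two runs from the same, possibly random, point, with defects $e$ and $e'$, satisfy
$$\max_t\mathbf E|M_t-M_t'|\le2\Bigl(e+e'+A\max_t\mathbf E|\Gamma_t-\Gamma_t'|\Bigr).\tag{5.1.2}$$

We can take $1/\zeta$ and $T$ polynomial in $n/\delta$ so that every exact run with standard Gaussian noise satisfies
$$\bigl|F_{j-1}(y)-\mathrm{pr}_{j-1}\mathbf EM_T\bigr|\le\delta.\tag{5.1.3}$$
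This is the usual Langevin estimate, cf. [Da17]. Indeed, $\xi_t=(Y_t-y)/\sigma$ obeys
$$\xi_{t+1}=(1-\zeta)\xi_t+\zeta a(\xi_t)+\sqrt{2\zeta-\zeta^2}\,g_{t+1},\qquad a(\xi)=\sigma\Pi_jF_j(y+\sigma\xi).$$
The deterministic part contracts distances by a factor of at most $1-\zeta/2$.

The diffusion $d\xi^*=(a(\xi^*)-\xi^*)\,dt+\sqrt2\,dB$ has the stationary law appearing in (4.2.1). Started from this law and observed at multiples of $\zeta$, it obeys the same recursion with an error of $L^2$ norm $O(\zeta^{3/2}\sqrt N)$ per step. After $T$ steps the distance between the two processes is thus $O(\sqrt N)\bigl((1-\zeta/2)^T+\sqrt\zeta\bigr)$, which gives (5.1.3). We may also assume that $\zeta$ and $\sqrt{2\zeta-\zeta^2}$ are rational.

**(5.2) The algorithm.** Let $K$ be a sufficiently large even constant multiple of $L$. Put
$$D=2K^2,\qquad\rho=\frac1{A_2K^2},$$
where $A_2$ is a sufficiently large constant integer. Call an array *$D$-Gaussian* if any $D$ of its scalar entries are independent standard Gaussians. We use the noise
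$$\tilde g=\rho\sum_{i=1}^{\rho^{-2}}\xi^{(i)},$$
where the $\xi^{(i)}$ are independent $D$-Gaussian arrays. This generator is due to Kane [Ka11]. Hermite expansions in one summand at a time are used to analyze it for polynomial threshold functions in [KM22].

To discretize a summand, divide $\mathbb R$ into $2^{2K}$ intervals of equal Gaussian measure. Select an interval for each entry by evaluating a random polynomial of degree less than $D$ over $\mathbb F_{2^{2K}}$. Independent Gaussian sampling within the selected intervals gives a $D$-Gaussian array. Using a suitable fixed rational point of each interval instead changes each entry by at most $2^{-K}$ on average.

We obtain a noise $\hat g$, determined by $O(\rho^{-2}DK)=O(K^7)$ bits, such that
$$\mathbf E|\Gamma_t(\hat g)-\Gamma_t(\tilde g)|\le\rho^{-1}N(T+1)2^{-K}.\tag{5.2.1}$$

Define $\hat F_j$ recursively.

- If $y$ is good, compute $\hat F_J(y)$ within $\delta$ of $F_J(y)$ by Lemma 4.4. Otherwise put $\hat F_J(y)=0$.
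- To compute $\hat F_{j-1}(y)$, form the run from $y$ with $M_t=\hat F_j(Y_t)$ for every seed of $\hat g$. Return the average of $\mathrm{pr}_{j-1}M_T$.

Before returning any $\hat F_j(y)$, clip its coordinates in the range of $\Pi_j$ to $[-d_j,d_j]$. By Lemma 4.3 this does not increase the error. Rounding toward zero to $K$ binary places adds a negligible error.

The recursion has constant depth, so $\hat F_0(0)$ is computed in time $e^{O(K^7)}$.

**(5.3) Lemma.** *Let $y\in E_{j-1}$. Let $g$ be $\rho$ times a sum of $\rho^{-2}$ or $\rho^{-2}-1$ independent $D$-Gaussian arrays of level $j$. Let $e$ be any random vector in the range of $\Pi_j$, possibly dependent on $g$, with $\|e\|_\infty\le\sigma^2d_j+\sigma^3$. Then*
$$\mathbf E\,\Theta_j(y+\sigma\Gamma_t+e)\le\Theta_{j-1}(y)+\delta.$$

*Proof.* Fix $U\in\mathcal C$. By Lemma 4.5(2), the corresponding term is bounded by a product in which each coordinate $u$ of $V_{k(j)}$ contributes $\psi_i(y_u+\sigma\Gamma_{t,u})$, with $i=I\tau_j$. The other factors are the same as in $\Theta_{j-1}(y)$. If all the arrays are standard Gaussian, independence and Lemma 4.5(3) give the claim without the term $\delta$.

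Now replace the arrays one at a time. Expand the product, as a function of the array $\xi$ being replaced, to order $K-1$. The Taylor polynomial has the same expectation under both laws. By Lemma 4.5(4), the remainder has expectation at most
$$O(1)^{L+K}\,\mathbf E\Bigl(\rho\sum_{u\in U}|\Gamma_t(\xi)_u|\Bigr)^K\le O(1)^{L+K}(\rho L\sqrt K)^K\le O(1)^L2^{-K}.$$
Sum over all arrays and all $U$. The total is at most $\delta$ when $K/L$ is large enough. $\square$

The following lemma is the main step. We approximate the entire nested computation by polynomials in the noise. These polynomials almost satisfy the equations of the computation, and this fact can be tested by moments of low degree. Stability then forces them to stay close to the true solution under the pseudorandom noise as well.

**(5.4) Lemma.** *For $y\in E_{j-1}$, let $M_T(g)$ be the last output of the exact run of level $j$ from $y$ with noise $g$. For standard Gaussian $g$,*
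$$\bigl|\mathbf EM_T(\tilde g)-\mathbf EM_T(g)\bigr|=O\Bigl(\rho^{-2}\sqrt N\bigl(\Theta_{j-1}(y)+\delta\bigr)\Bigr).$$

*Proof.* Replace the $\rho^{-2}$ summands one at a time. Write the noise as $g^\circ+\rho\xi$, where $g^\circ$ contains the other summands. Let $\mathbf E$ refer to standard Gaussian $\xi$, and $\mathbf E'$ to $D$-Gaussian $\xi$. It suffices to prove
$$|\mathbf E'M_T-\mathbf EM_T|=O\bigl(\sqrt N(\Theta_{j-1}(y)+\delta)\bigr).\tag{5.4.1}$$

*Step 1: nested runs.* Introduce independent standard Gaussian noises of levels $j+1,\dots,J$. A string $\mathbf t=(t_j,\dots,t_i)$ with entries in $\{0,\dots,T\}$ has *level* $i$. The empty string has level $j-1$, and we put $Y_\emptyset=y$.

Given $Y_{\mathbf t}$ of level $i-1$, let $(Y_{\mathbf t,t},M_{\mathbf t,t})_{t\le T}$ be the exact run of level $i$ from $Y_{\mathbf t}$. Quantities of level $i$ depend only on noises of levels at most $i$. If $\mathbf t$ has level $i$ with $j\le i<J$, then (5.1.3) gives
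$$\bigl|M_{\mathbf t}-\mathrm{pr}_i\,\mathbf E_{i+1}M_{\mathbf t,T}\bigr|\le\delta,\tag{5.4.2}$$
where $\mathbf E_{i+1}$ averages over the noise of level $i+1$.

Regard these vectors as functions of the noise of level $j$, with the deeper noises fixed. By (5.1.1), (3.4.1) and $2A\sigma^2\le1/2$,
$$[Y_{\mathbf t,t}](\lambda)\le[Y_{\mathbf t}](\lambda)+\lambda+\tfrac12\max_{s<t}[Y_{\mathbf t,s}](\lambda),$$
provided that the terms in the maximum are at most $1/(2AK)$. By induction, $[Y_{\mathbf t}](\lambda)\le4^J\lambda$ for $\lambda\le4^{-J}/(2AK)$. This argument works for every truncation order. Hence all $Y_{\mathbf t}$ and $M_{\mathbf t}$ are $A_3$-regular, for a constant $A_3$ independent of $T$, $K$ and $A_2$.

*Step 2: truncation.* Fix all randomness except $\xi$. Let a tilde denote the part of degree less than $K$ in the Hermite expansion in $\xi$. Let a bar denote the part of degree zero.

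Let $f$ be a coordinate of $Y_{\mathbf t}$ or $M_{\mathbf t}$, with Hermite components $f_k$. Gaussian integration by parts gives
$$\|f_k\|_2=\frac{\|\mathbf ED_\xi^kf\|}{\sqrt{k!}}\le(A_3\rho)^k(k!)^{3/2},\qquad\|f-\tilde f\|_2\le\frac{\sup\|D_\xi^Kf\|}{\sqrt{K!}}\le2^{-K}.\tag{5.4.3}$$
Gaussian hypercontractivity states that $\|f_k\|_{2K}\le(2K)^{k/2}\|f_k\|_2$. Summing a geometric series, we obtain
$$\|\tilde f-\bar f\|_{2K}\le4A_3\rho\sqrt K.\tag{5.4.4}$$
This bound involves only moments of degree at most $D$. It therefore holds under both laws of $\xi$.

The equations (5.1.1) are linear, so the pairs $(\tilde Y_{\mathbf t,t},\tilde M_{\mathbf t,t})$ form a run from $\tilde Y_{\mathbf t}$ with the same noise.

Truncation is a contraction in Gaussian $L^2$, and it commutes with $\mathbf E_{i+1}$. Applying it to (5.4.2) and matching second moments gives
$$\mathbf E'\bigl|\tilde M_{\mathbf t}-\mathrm{pr}_i\,\mathbf E_{i+1}\tilde M_{\mathbf t,T}\bigr|\le\delta.\tag{5.4.5}$$

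Let $e_i$ be the maximum of $\mathbf E'|\tilde M_{\mathbf t}-F_i(\tilde Y_{\mathbf t})|$ over the strings of level $i$.

*Step 3: the last level.* Fix a string of level $J$ and omit it from the notation. The barred vectors also form runs, with noise $g^\circ$ at level $j$. Their drifts obey the bounds $d_i$, since they are averages of exact drifts. Successive applications of Lemma 5.3, together with (4.5.1), give
$$\mathbf P(\bar Y\text{ is not good})\le\Theta_{j-1}(y)+J\delta.\tag{5.4.6}$$

Condition again on everything except $\xi$. If $\bar Y$ is not good, we use $\mathbf E'|\tilde M-F_J(\tilde Y)|=O(\sqrt N)$. This holds because each coordinate of $\tilde M$ has $L^2$ norm at most $A$ under both laws.

Suppose that $\bar Y$ is good. Put $v=\tilde Y-\bar Y$ and fix an output coordinate $u$. Let $U$ be the set of at most $qL$ coordinates supplied by Lemma 4.4. Let $v_U$ be $v$ with all other coordinates set to zero. Then
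$$F_J(\tilde Y)_u=F_J(\bar Y+v_U)_u\quad\text{whenever }\|v\|_\infty\le\eta.$$
By (5.4.4), the exceptional event has probability at most $N4^{-K}$ under either law.

Let $p$ be the Taylor polynomial of $F_J(\bar Y+\cdot)_u$ of degree $K-1$. By regularity, its remainder at $v_U$ is at most $(AK|v_U|)^K$. By (5.4.4), the $L^2$ norm of this remainder is at most
$$\bigl(4AA_3K\sqrt{qL}\,\rho\sqrt K\bigr)^K\le2^{-K}.$$
Thus, under both laws,
$$\|F_J(\tilde Y)_u-p(v_U)\|_2=O(\sqrt N2^{-K}).\tag{5.4.7}$$

Under the Gaussian law, (5.4.3) and the identity $M=F_J(Y)$ give $\|\tilde M_u-F_J(\tilde Y)_u\|_2=O(\sqrt N2^{-K})$. So the polynomial $\tilde M_u-p(v_U)$ has Gaussian $L^2$ norm $O(\sqrt N2^{-K})$. Its square has degree at most $D$, so it has the same norm under the $D$-Gaussian law.

Using (5.4.7) once more and summing over $u$, we get $\mathbf E'|\tilde M-F_J(\tilde Y)|=O(N2^{-K})=O(\delta)$. Together with (5.4.6), this proves
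$$e_J=O\bigl(\sqrt N(\Theta_{j-1}(y)+\delta)\bigr).$$

*Step 4: the other levels.* Let $\mathbf t$ have level $i$, where $j\le i<J$. Compare the truncated run from $\tilde Y_{\mathbf t}$ with the exact run from the same point, driven by the same noise. By (5.1.2), their last outputs differ by at most $2e_{i+1}$ in expectation.

The noise of level $i+1$ is standard Gaussian and independent of $\tilde Y_{\mathbf t}$. Hence (5.1.3) applies to the exact run. With (5.4.5), this gives
$$e_i\le2e_{i+1}+2\delta.$$
Since $J$ is a constant, $e_j=O(e_J+\delta)$.

Finally, (5.1.2) at level $j$ gives $\mathbf E'|M_T-\tilde M_T|\le2e_j$. Matching moments gives $\mathbf E'\tilde M_T=\mathbf E\tilde M_T=\mathbf EM_T$. This proves (5.4.1). $\square$

**(5.5) Proof of Theorem 1.3.** We show by downward induction on $j$ that
$$|\hat F_j(y)-F_j(y)|=O\bigl(\rho^{-2}\sqrt N(\Theta_j(y)+\delta)\bigr)\quad\text{for all }y\in E_j.\tag{5.5.1}$$
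For $j=J$, this follows from Lemma 4.4 and (4.5.1).

Suppose that (5.5.1) holds at level $j$. Let $(\hat Y_t,\hat M_t)$ be the run used to compute $\hat F_{j-1}(y)$, with a uniformly random seed. Because of the clipping,
$$\hat Y_t=y+\sigma\Gamma_t(\tilde g)+e,\qquad\|e\|_\infty\le\sigma^2d_j+\sigma^3,$$
unless $|\Gamma_t(\hat g)-\Gamma_t(\tilde g)|>\sigma^2$. By (5.2.1) and the bound $\sup\Theta_j\le e^{O(L)}$, this exceptional event contributes at most $\delta$ to $\mathbf E\Theta_j(\hat Y_t)$. Lemma 5.3 gives
$$\mathbf E\Theta_j(\hat Y_t)\le\Theta_{j-1}(y)+2\delta.$$
So the run has defect $O\bigl(\rho^{-2}\sqrt N(\Theta_{j-1}(y)+\delta)\bigr)$.

Compare it by (5.1.2) with the exact run driven by $\tilde g$. Then apply Lemma 5.4 and (5.1.3). This proves (5.5.1) at level $j-1$.

By (4.5.1), we have computed $F_0(0)$ within $O(K^4\sqrt N\delta)$.

To estimate $\mu(x_v=a)$, number the classes so that $v\in V_1$, and order the colors so that $a$ is first. If $a\notin\mathcal L_v$ or $|\mathcal L_v|=1$, the marginal is known. Otherwise $x_v=a$ exactly when $\ell_{v,a}=1$, and (4.2.2) determines the marginal. Taking $\delta$ to be a small constant times $(\epsilon/n)^3$, we obtain each marginal within $\epsilon/(10qn)$.

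Pin a variable to the color with the largest estimated marginal, and repeat. Each resulting system is permissive and has the same parameters. At the end we have an assignment $x^*$ and estimates of the $n$ conditional probabilities whose product is $w(x^*)/Z$. Each of these probabilities is at least $1/(2q)$, so its logarithm is known within $\epsilon/(2n)$.

This gives $\ln Z$ within $\epsilon$. The total time is $e^{O(K^7)}$, where $K=O(\ln(n/\epsilon))$. $\square$

**(5.6) Proof of Theorem 1.5.** Adding a multiple of the identity to $Q$ multiplies $Z$ by a known factor. After such a shift and a negligible rounding, we may assume that $Q=BB^{\mathsf T}$ with $B$ rational and $\|Q\|\le1-\gamma/2$. The Hubbard–Stratonovich identity reads
$$Z=\mathbf E\prod_{i=1}^n2\cosh(h+Bg)_i.$$
Hence the vector of mean spins is $\mathbf EF(h+B\xi^*)$. Here $F$ applies $\tanh$ to each coordinate, and $\xi^*$ has the Gaussian law reweighted by the product above.

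Use runs of a single level from $y=h$. In (5.1.1), replace $\sigma\Gamma_t$ by $B\Gamma_t$, and replace $\sigma^2\Pi_j$ by $Q$. Since $F$ is 1-Lipschitz, (5.1.2) and (5.1.3) hold with constants depending on $\gamma$.

For $\lambda$ below a constant depending on $\gamma$, we have $[F](\lambda)\le(1+\gamma/4)\lambda$. So Step 1 of Lemma 5.4 holds with $1-\gamma/4$ in place of $1/2$.

Each coordinate of $F$ depends on just one coordinate, at every point. In Steps 2–4 every point therefore counts as good, and the terms $\Theta_j$ and the clipping are omitted.

We obtain the mean spins within $O(K^4\sqrt n\,\delta)$ in time $e^{O(K^7)}$. Pinning a spin changes $h$ and replaces $Q$ by a principal submatrix, which satisfies the same spectral condition. We conclude as in Section 5.5. $\square$
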